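\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{cite}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\Pb}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Id}{\mathbf{1}}
\newcommand{\I}{{\rm i}}
\newcommand{\D}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\Add}{\mathrm{Add}}
\newcommand{\Rem}{\mathrm{Rem}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newtheorem{rem}[prop]{Remark}

\title{The stochastic heat equation limit of a totally asymmetric growth model in $2+1$ dimensions}
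\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle
\sloppy
\begin{abstract}
The growth dynamics of Borodin and Ferrari on lozenge tilings can be run along each of the three coordinate axes. We run the three versions simultaneously, at fixed rates. We prove that if the Hessian of the speed of growth vanishes, then the stationary height fluctuations converge under diffusive scaling to the additive stochastic heat equation. This happens at the symmetric slope for equal rates, and at every non-extremal slope for exactly one ratio of the rates. The dynamics is totally asymmetric and no parameter is rescaled. The proof uses a second class particle for stepped surfaces and the combinatorial identity of Chhita and Ferrari for the speed of growth.
\end{abstract}

\section{Introduction}\label{SectIntro}
The subject of this paper is the space-time scaling limit of a randomly growing surface in \mbox{$2+1$ dimensions}. The surface is a stack of unit cubes, or equivalently a \emph{lozenge tiling} of the plane, and it grows by the deposition of straight \emph{towers} of cubes. With towers parallel to one axis, this is the model of Borodin and Ferrari~\cite{BF08}. Toninelli~\cite{Ton15} proved that it preserves the translation invariant Gibbs measures, and Chhita and Ferrari~\cite{CF15} computed the \emph{speed of growth} $v$ as a function of the slope.

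The speed is expected to determine the fluctuations as well as the limit shape. Its Hessian is the nonlinearity of the associated KPZ equation, and the signature of the Hessian should select the universality class~\cite{Wol91}. The reference object is the equation without nonlinearity, the \emph{additive stochastic heat equation} or \emph{Edwards--Wilkinson equation}. It was obtained from the $q$-Whittaker growth model in~\cite{BCT17,BCF18}, after a preliminary limit $q\to1$ which makes the dynamics linear. For tiling dynamics at fixed rates one knows Gaussian fluctuations along space-like paths~\cite{BF08}, logarithmic bounds on the variance~\cite{Ton15,CFT19} and the hydrodynamic limit~\cite{LT22}. A space-time scaling limit is missing; see the recent discussion in~\cite{CGT26}.

A non-zero Hessian is expected to rule out diffusive scaling. The diffusivity of the anisotropic KPZ equation diverges logarithmically~\cite{CET23}. Gaussian limits with logarithmic corrections were recently proved for the stochastic Burgers equation~\cite{CMT25} and for the asymmetric exclusion process~\cite{Mou26} in two dimensions. These works, like the diffusive limit of the exclusion process in $d\geq3$~\cite{LY97,CLO01}, use the chaos decomposition of a Gaussian or product stationary measure. No such tool is known for tilings, whose Gibbs measures have hard constraints and slowly decaying correlations.

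We allow towers in all three directions, with rates $\gamma_1,\gamma_2,\gamma_3$. The Hessian of $v$ then has the anisotropic KPZ signature, except that for each slope there is one ratio of the rates at which it vanishes. In all these degenerate cases we prove convergence to the stochastic heat equation under diffusive scaling; see Theorem~\ref{ThmMain}. The simplest example is the most symmetric one, with equal rates and equal densities of the three lozenges. To our knowledge this is the first space-time scaling limit for an irreversible lattice growth model in $2+1$ dimensions at fixed rates. We do not treat the case of a non-zero Hessian, which includes the original model of~\cite{BF08}.

The proof establishes a fluctuation--dissipation relation in the sense of~\cite{LY97}, by a different method. The first ingredient is a \emph{second class tower}, a marked tower carried along by the dynamics. It plays the role of the Helffer--Sj\"ostrand walk of reversible $\nabla\phi$ models~\cite{GOS01}. Since it is a Markov process, Kozlov's uniqueness argument for the environment seen from a particle~\cite{Koz85} can replace the sector condition. The second ingredient is the identity of~\cite{CF15}, which expresses the mean growth rate in \emph{any} finite graph through one entry of the inverse Kasteleyn matrix. We apply it in a box with random boundary conditions.

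\section{Model and results}\label{SectModel}

\subsection{The growth model}
A \emph{stepped surface} is a set $\eta\subset\Z^3$ of cubes which is decreasing for the coordinatewise order and meets each line parallel to an axis in a proper half-line. Let $\Lambda=\Z^3/\Z(1,1,1)$ be the triangular lattice. We write $e_1,e_2,e_3$ both for the unit vectors and for their images in $\Lambda$, and $\{i,j,k\}$ stands for $\{1,2,3\}$. The \emph{height} $h(x)$ is the maximum of $(c_1+c_2+c_3)/3$ over the cubes $c\in\eta$ above $x\in\Lambda$. Adding a cube raises one height by one. We have
\begin{equation}\label{eqHeight}
h(x+e_i)-h(x)=\tfrac13-n_i(x),
\end{equation}
where $n_i(x)\in\{0,1\}$ indicates that the edge $(x,x+e_i)$ is covered by a lozenge, which is then said to be of type $i$. We identify $\eta$ with its tiling when the additive constant in $h$ plays no role, and we denote translations by $\tau_x$.

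If $c\notin\eta$ and $c-e_j,c-e_k\in\eta$, then $\eta\cup\{c-me_i:m\geq0\}$ is a stepped surface. The new cubes form an \emph{addable tower}. We label it by $g=(x,i)$, where $x$ is the projection of $c$, and call the new surface $\eta^g$. In terms of the tiling, $g$ is addable if and only if $n_j(x-e_j)=n_k(x-e_k)=1$. Its length is $\min\{m\geq1:n_i(x-me_i)=1\}$.

Similarly, if $c\in\eta$ and $c+e_j,c+e_k\notin\eta$, then the cubes $c+me_i\in\eta$, $m\geq0$, form a \emph{removable tower} $f=(x,i)$ with \emph{base} $c$ and length $|f|$. Removing it gives the surface $\eta_f$. We denote the two sets of labels by $\Add(\eta)$ and $\Rem(\eta)$. The cubes added by $g$ form a removable tower $\hat g$ of $\eta^g$, and $(\eta,g)\mapsto(\eta^g,\hat g)$ is a bijection.

Fix $\gamma_1,\gamma_2,\gamma_3>0$ and set $\gamma_{(x,i)}=\gamma_i$. Each addable tower $g$ is added at rate $\gamma_g$, and nothing is ever removed. The generator and its time reversal are
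\begin{equation}
LF(\eta)=\sum_{g\in\Add(\eta)}\gamma_g\big(F(\eta^g)-F(\eta)\big),\qquad L^*F(\eta)=-\sum_{f\in\Rem(\eta)}\gamma_f\nabla_fF(\eta),
\end{equation}
where $\nabla_fF(\eta)=F(\eta)-F(\eta_f)$ if $f\in\Rem(\eta)$, and $\nabla_fF(\eta)=0$ otherwise. The choice $\gamma=(1,0,0)$ would give the dynamics of~\cite{BF08}, in the formulation of~\cite{Ton15}. The height at $x$ increases at rate
\begin{equation}\label{eqV}
V(x)=\sum_{i}\gamma_iV_i(x),\qquad V_i(x)=\sum_{m\geq0}\prod_{l=0}^m n_j(x+le_i-e_j)\,n_k(x+le_i-e_k).
\end{equation}

\subsection{Stationary measures and dimer representation}
Fix a slope $\rho=(\rho_1,\rho_2,\rho_3)$ with $\rho_i>0$ and $\sum_i\rho_i=1$. Set $\theta_i=\pi\rho_i$ and $a_i=\sin\theta_i$. Let $\mu$ be the ergodic Gibbs measure with $\E[n_i(x)]=\rho_i$~\cite{KOS03,Shef05}. Given the tiling outside a finite region, it is uniform inside. We embed $\Lambda$ in $\R^2$ so that $|e_i|$ is proportional to $a_i$ and there is one vertex per unit area. Constants $c,C$ may depend on $\rho$ and $\gamma$.

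\begin{thm}[Gaussian free field, see~\cite{KenLectures,dT07,Bou07}]\label{ThmGFF}
For $\varphi\in C_c^\infty(\R^2)$ with $\int\varphi=0$, the variables $N^{-2}\sum_x\varphi(x/N)(h(x)-\E[h(x)])$ converge, in law and in second moment, to the centered Gaussian field with covariance $\pi^{-1}\int\varphi\,(-\Delta)^{-1}\varphi'$.
\end{thm}

\begin{thm}[Theorem~2.4 of~\cite{Ton15}, infinitesimal form]\label{ThmTon}
For each direction of the towers, and hence for their sum, $\E[LF]=0$ for all local functions $F$ of the tiling.
\end{thm}

A tiling is a dimer covering of the honeycomb graph whose vertices are the triangles $b_x=\{x,x+e_1,x-e_3\}$ (black) and $w_x=\{x,x+e_1,x-e_2\}$ (white). The neighbours of $w_x$ are $b_x$, $b_{x+e_3}$, $b_{x-e_2}$, through edges of type $1,2,3$. The Kasteleyn matrix $\K$ gives weight $a_i$ to the edges of type $i$. By~\cite{KOS03}, $\mu$ is determinantal with
\begin{equation}\label{eqK}
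\K^{-1}(b_x,w_y)=J_0(x-y),\quad J_0(x)=\int\frac{e^{\I k\cdot x}}{P(k)}\,\D k,\quad P(k)=a_1+a_2e^{\I k\cdot e_3}+a_3e^{-\I k\cdot e_2},
\end{equation}
where $\D k$ is the uniform probability measure on the dual torus. For a finite subgraph $\Gamma$ we write $\K_\Gamma$ for the restriction of $\K$ and $Z_\Gamma$ for the weighted partition function. As in~\cite{CF15}, we use Proposition~7.10 of~\cite{Pet12}: there are hexagonal regions $G_n$, exhausting the plane, such that $\K_{G_n}^{-1}\to\K^{-1}$ entrywise. In particular their dimer measures converge to $\mu$.

\begin{thm}[Proposition~3.5 and Theorem~2.7 of~\cite{CF15}]\label{ThmCF}
Let $b,w$ be the two triangles at $x$ which contain neither $x+e_i$ nor $x-e_i$. Let $V_i^{<m}(x)$ be the sum of the first $m$ terms of $V_i(x)$ in (\ref{eqV}). If $\Gamma$ is a finite tileable subgraph without holes containing the ball of radius $Cm$ around $x$, then
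\begin{equation}\label{eqCFfinite}
-\frac{a_ja_k}{a_i}\K_\Gamma^{-1}(b,w)=\frac{a_ja_k}{a_i}\frac{Z_{\Gamma\setminus\{b,w\}}}{Z_\Gamma}\geq\E_\Gamma[V_i^{<m}(x)].
\end{equation}
Under $\mu$ it holds
\begin{equation}\label{eqCFinfinite}
\E[V_i(x)]=-\frac{a_ja_k}{a_i}\K^{-1}(b,w)=\frac{a_ja_k}{\pi a_i}.
\end{equation}
\end{thm}

\subsection{The scaling limit}
Give each label $g$ a Poisson clock of rate $\gamma_g$. Let $\eta^{(\ell)}_t$ be the finite range process, started from $\eta_0\sim\mu$, in which a ring of $g$ adds the tower if it is addable and has length at most $\ell$.

\begin{prop}\label{PropExist}
Almost surely, in every bounded region of space-time, $\eta^{(\ell)}$ does not depend on $\ell$ for $\ell$ large. The limit $\eta_t$ is stationary with marginal $\mu$. It adds the tower $g$ with intensity $\gamma_g\Id_{g\in\Add(\eta_t)}$, and its time reversal removes the tower $f$ with intensity $\gamma_f\Id_{f\in\Rem(\eta_t)}$.
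\end{prop}

This is proved in Appendix~\ref{AppExist}. Let $h_t$ be the height function of $\eta_t$, with $h_0(0)=0$, and let $\bar h_t=h_t-\E[h_t]$. By (\ref{eqCFinfinite}), the speed of growth and the characteristic velocity are
\begin{equation}\label{eqSpeed}
v(\rho)=\sum_i\gamma_i\frac{a_ja_k}{\pi a_i},\qquad u=\sum_iu_ie_i\quad\textrm{with}\quad u_i=\gamma_j\frac{a_k^2}{a_j^2}+\gamma_k\frac{a_j^2}{a_k^2}.
\end{equation}
A short computation (see Appendix~\ref{AppHess}) gives $\D v=\sum_iu_i\,\D\rho_i$ and the following.

\begin{prop}\label{PropHess}
The Hessian of $v$ vanishes at $\rho$ if and only if
\begin{equation}\label{eqRates}
\gamma_1:\gamma_2:\gamma_3=\sin^4\theta_1:\sin^4\theta_2:\sin^4\theta_3.
\end{equation}
Otherwise its determinant is negative.
\end{prop}

For $\varphi\in C_c^\infty(\R^2)$ with $\int\varphi=0$ we define the fluctuation field
\begin{equation}\label{eqField}
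H^N_t(\varphi)=\sum_{x\in\Lambda}\varphi_{N^2t}(x)\,\bar h_{N^2t}(x),\qquad\varphi_s(x)=\frac1{N^2}\,\varphi\Big(\frac{x-us}{N}\Big).
\end{equation}

\begin{thm}\label{ThmMain}
Assume that the Hessian of $v$ vanishes at $\rho$. Then there is $\nu\in(0,\infty)$ such that $H^N$ converges as $N\to\infty$ to the stationary solution of
\begin{equation}\label{eqSHE}
\partial_tH=\nu\Delta H+\sqrt{2\nu/\pi}\;\xi,
\end{equation}
where $\xi$ is space-time white noise on $\R_+\times\R^2$ and $H_0$ is the field of Theorem~\ref{ThmGFF}. That is, for all $T>0$ and all test functions $\varphi^1,\ldots,\varphi^m$ as above, $(H^N_t(\varphi^l))_{l\leq m}$ converges in law in $D([0,T],\R^m)$ to $(H_t(\varphi^l))_{l\leq m}$. Moreover $\nu\geq\pi v^2/(2\lambda)$, where $\lambda=\sum_i\gamma_i\E[n_j(0)n_k(0)]$ is the number of jumps per site and unit time.
\end{thm}

\begin{rem}
For $\gamma=(1,1,1)$ and $\rho=(\frac13,\frac13,\frac13)$ the surface moves at speed $3\sqrt3/(2\pi)$ and $u=0$. In general, if the numbers $\gamma_i^{1/4}$ are the sides of a non-degenerate triangle, then the theorem applies at exactly one slope, given by the angles of this triangle.
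\end{rem}

\section{Proof of Theorem~\ref{ThmMain}}\label{SectProof}
The strategy is to write the nonlinear part of the growth rate as the divergence of a square integrable flow on the space of tilings, and then to turn the time integral of this divergence into a martingale. Section~\ref{SectFlows} introduces flows. Section~\ref{SectTower} shows that the second step is possible on a subspace of flows of codimension at most one. Section~\ref{SectStatic} carries out the first step; only there do we use (\ref{eqRates}). In Section~\ref{SectEnd} the missing dimension is accounted for by a second order operator acting on $h$.

We start with three facts about $\mu$. First, by the Gibbs property, for $\Psi\geq0$,
\begin{equation}\label{eqSwap}
\E\sum_{g\in\Add(\eta)}\gamma_g\Psi(\eta^g,\hat g)=\E\sum_{f\in\Rem(\eta)}\gamma_f\Psi(\eta,f).
\end{equation}
Together with $\E[L(FG)]=0$ this gives $\E[F\,LG]=\E[G\,L^*F]$ for local $F,G$.

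Second, on a line parallel to $e_i$ the variables $n_i$ form a discrete sine process, whose kernel is an orthogonal projection. Hadamard's inequality gives $\E[e^{\sum\psi(x)n_i(x)}]\leq\prod\E[e^{\psi(x)n_i(x)}]$ for $\psi$ of constant sign on the line. So a centered linear statistic of $r$ sites of the line, with bounded coefficients, is $O(\sqrt r)$ in every $L^p$. Also, a \emph{gap}, that is, a run of $\ell$ consecutive sites of the line with $n_i=0$, has probability at most $(1-\rho_i)^\ell$. Hence the lengths of the towers and the variables $V_i(x)$ have exponential tails.

Third, call $F$ \emph{quasi-local} if $F=\sum_rF_r$, where $F_r$ depends on the ball of radius $r$ and every $L^p$ norm of $F_r$ decays faster than any power of $r$. The exponential tails, (\ref{eqSwap}) and H\"older's inequality give $\|LF_r\|_p+\|L^*F_r\|_p\leq C_pr^{C}\|F_r\|_{4p}$. So $L$ and $L^*$ preserve quasi-locality, and the adjoint relation and Dynkin's formula extend to quasi-local functions.

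\subsection{Flows and martingales}\label{SectFlows}
A \emph{flow} is a function $\Psi(\eta,f)$ of a tiling and a label, which vanishes unless $f\in\Rem(\eta)$. Its energy and its divergence are
\begin{equation}
\CE(\Psi)=\E\sum_f\gamma_f\Psi(\eta,f)^2,\qquad\dv\Psi(\eta)=\sum_f\gamma_f\Psi(\eta,f)-\sum_{g\in\Add(\eta)}\gamma_g\Psi(\eta^g,\hat g).
\end{equation}
We only take divergences when these sums converge absolutely in $L^1$. By (\ref{eqSwap}),
\begin{equation}\label{eqIBP}
\E[F\dv\Psi]=\E\sum_f\gamma_f\Psi(\eta,f)\nabla_fF(\eta).
\end{equation}

Let $\Psi_s$ be a family of flows. Let $A_t$ be the sum of $\Psi_s(\eta_s,\hat g)$ over all towers $g$ added at times $s\leq t$. By Proposition~\ref{PropExist}, the two sums in $\dv\Psi_s$ are the intensities of $A$ for the reversed and for the forward process. Thus
\begin{equation}\label{eqLZ}
\int_0^t\dv\Psi_s(\eta_s)\,\D s=M_t-M_t^*,
\end{equation}
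where $M$ is a martingale and the increments of $M^*$ form a martingale in reversed time. This is the forward--backward decomposition of~\cite{LZ88}. Both martingales have variance $\int_0^t\CE(\Psi_s)\D s$, so Doob's inequality gives
\begin{equation}\label{eqIto}
\E\Big[\sup_{t\leq S}M_t^2\Big]+\E\bigg[\sup_{t\leq S}\Big(\int_0^t\dv\Psi_s(\eta_s)\,\D s\Big)^2\bigg]\leq C\int_0^S\CE(\Psi_s)\,\D s.
\end{equation}
In particular, flows of energy $o(N^{-2})$ are negligible up to time $N^2T$.

Let $\CH$ be the Hilbert space of translation invariant flows, with norm $\|\Psi\|^2=\sum_i\gamma_i\E[\Psi(\eta,(0,i))^2]$. We set $\varphi_s(f)=\varphi_s(x)$ for $f=(x,i)$. For $\Psi\in\CH$ and the flows $\varphi_s\Psi$, we denote by $I^N_t(\Psi)$ the integral and by $M^N_t(\Psi)$ the forward martingale in (\ref{eqLZ}), both at time $N^2t$. By (\ref{eqIto}), their suprema over $t\leq T$ are $O(\|\Psi\|)$ in $L^2$. We call a sequence of processes \emph{$C$-tight} if it is tight and its limit points are continuous.

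\begin{lem}\label{LemMart}
Let $\Psi\in\CH$. Jointly in $\varphi$, the martingales $M^N(\Psi)$ converge to Brownian motions with covariance $t\|\Psi\|^2\int\varphi\varphi'$. The processes $I^N(\Psi)$ are $C$-tight.
\end{lem}
\begin{proof}
The predictable bracket is $\int_0^{N^2t}\sum_x\varphi_s(x)\varphi'_s(x)\,\tau_xG(\eta_s)\,\D s$ for an integrable function $G$, and $\E[G]=\|\Psi\|^2$ by (\ref{eqSwap}). It converges in $L^1$ by stationarity and the spatial ergodic theorem. The jumps are $O(N^{-2}|\Psi|)$, so Lindeberg's condition holds and the martingale central limit theorem applies. The same is true for $M^*$, and (\ref{eqLZ}) gives the last claim.
\end{proof}

\subsection{The second class tower}\label{SectTower}
Mark a removable tower $f$ of $\eta$. When a tower $g$ is added, the mark becomes
\begin{equation}
f^g=\begin{cases}f,&\textrm{if }f\in\Rem(\eta^g),\\ \hat g,&\textrm{otherwise.}\end{cases}
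\end{equation}
So a mark of type $i$ with base $c$ waits until $c+e_j$ or $c+e_k$ is added, and then moves to the tower which has just arrived. The generator of the pair $(\eta,f)$ acts on flows by
\begin{equation}
\CQ\beta(\eta,f)=\sum_{g\in\Add(\eta)}\gamma_g\big(\beta(\eta^g,f^g)-\beta(\eta,f)\big),\qquad f\in\Rem(\eta).
\end{equation}

\begin{lem}\label{LemIntertwine}
Assume that each $\beta(\cdot,f)$ is a local function, and that only finitely many of them are non-zero. Then $L\dv\beta=\dv\CQ\beta$.
\end{lem}
\begin{proof}
A single move cannot replace a removable tower by one with the same label and a different base. So we may think of a label $f$ as a base $c$ and a direction $i$, and of $\eta_f$ as $\eta\setminus\{c+me_i:m\geq0\}$. Removals then commute, and a removable tower stays removable under other removals as long as its base is present. Hence, for a local function $F$ and $f,f'\in\Rem(\eta)$,
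\begin{equation}
\nabla_{f'}F(\eta_f)-\nabla_{f'}F(\eta)=\nabla_fF(\eta_{f'})-\nabla_fF(\eta).
\end{equation}
Summing over $f'$ gives, for $f\in\Rem(\eta)$,
\begin{equation}\label{eqCommute}
\nabla_fL^*F(\eta)=L^*\nabla_fF(\eta)+\sum_{f'\in\Rem(\eta_f)\setminus\Rem(\eta)}\gamma_{f'}\nabla_{f'}F(\eta_f).
\end{equation}
On the other hand, for $f'\in\Rem(\eta)$,
\begin{equation}\label{eqQsplit}
\CQ\beta(\eta,f')=L[\beta(\cdot,f')](\eta)+\sum_{g:\,f'\notin\Rem(\eta^g)}\gamma_g\beta(\eta^g,\hat g).
\end{equation}
Multiply (\ref{eqCommute}) by $\gamma_f\beta(\eta,f)$ and (\ref{eqQsplit}) by $\gamma_{f'}\nabla_{f'}F(\eta)$, sum over the labels and take expectations. The first terms on the right sides agree because $L^*$ is the adjoint of $L$. The second terms agree by (\ref{eqSwap}). By (\ref{eqIBP}), the left sides are $\E[F\,L\dv\beta]$ and $\E[F\dv\CQ\beta]$.
\end{proof}

Call $\beta\in\CH$ \emph{local} if $\beta(\eta,f)$ depends only on the type of $f$ and on the tiling in a ball around $f$.

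\begin{prop}\label{PropLiouville}
The closure of $\{\CQ\beta:\beta\textrm{ local}\}$ has codimension at most one in $\CH$.
\end{prop}
\begin{proof}
Otherwise there is $m\in\CH$, $m\neq0$, which is orthogonal to all $\CQ\beta$ and to the constant flow $1$. Consider the states $z=(\eta,f)$ up to translation. The sets $A_\pm=\{z:\pm m(z)>0\}$ both have positive measure.

\emph{Step 1: $m$ is invariant.} Let $Q^{(\ell)}_s$ and $\CQ^{(\ell)}$ be the semigroup and the generator of the marked process built on $\eta^{(\ell)}$. By Appendix~\ref{AppExist} this process has a limit as $\ell\to\infty$, whose transition kernel we call $Q_s$. If $\beta'$ is local with radius $r$, the exponential tails give
\begin{equation}\label{eqQbounds}
\|\CQ\beta'\|\leq Cr^2\sup|\beta'|,\qquad\|(\CQ-\CQ^{(\ell)})\beta'\|\leq Cr^2e^{-c\ell}\sup|\beta'|.
\end{equation}
Fix a local $\beta$ and let $s\leq1$. In the truncated process, the mark and any disagreement between two configurations move by steps of size $O(\ell)$ at rate $O(\ell^2)$. So for $r\geq C\ell^3$ the function $Q_s^{(\ell)}\beta$ is uniformly within $Ce^{-cr/\ell}$ of a local flow of radius $r$. Summing (\ref{eqQbounds}) over $r$, we find that $\langle m,\CQ Q^{(\ell)}_s\beta\rangle=0$ and
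\begin{equation}
\Big|\frac{\D}{\D s}\langle m,Q^{(\ell)}_s\beta\rangle\Big|=\big|\langle m,(\CQ^{(\ell)}-\CQ)Q_s^{(\ell)}\beta\rangle\big|\leq C\ell^Ce^{-c\ell}.
\end{equation}
Thus $\langle m,Q_1\beta\rangle=\langle m,\beta\rangle$, that is, $m$ is the density of a finite signed measure which is invariant under $Q_1$. The positive and negative parts of such a measure are invariant too. Therefore
\begin{equation}\label{eqClosed}
Q_1(z,A_\pm)=1\quad\textrm{for almost every }z\in A_\pm.
\end{equation}

\emph{Step 2: finitely many moves do not matter.} Let $z\in A_\pm$ be typical, and let $z'$ be obtained from $z$ by adding towers $g_1,\ldots,g_n$ in this order. We claim that $Q_1(z',A_\pm)=1$. Insert extra rings of $g_1,\ldots,g_n$ at ordered uniform times in $[0,\epsilon]$. The new law of the clocks is absolutely continuous with respect to the old one. So the process started from $z$ is still in $A_\pm$ at time $1$.

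Take a ball containing a neighbourhood of the mark and of the towers $g_l$. With probability tending to one as $\epsilon\to0$, no original clock in this ball rings before time $\epsilon$, and the original process from $z$ does not change in the ball before time $\epsilon$. On this event, the process from $z$ with the extra rings coincides from time $\epsilon$ on with the process from $z'$ without them. This proves the claim.

\emph{Step 3: two marks can be merged.} By ergodicity of $\mu$, almost every $\eta$ has removable towers $f_\pm$ with $(\eta,f_\pm)\in A_\pm$. Take a cube $c^*$ which exceeds both bases strictly in every coordinate. Only finitely many cubes $c\leq c^*$ are missing from $\eta$. Add them one at a time, in an order compatible with the coordinatewise order. A single cube is a tower of each of the three types. We add $c^*$ with type $1$. We add any other $c$ with a type $i$ such that $c+e_j\leq c^*$ for some $j\neq i$. Then every position of the mark other than $c^*$ is abandoned later on. So both $(\eta,f_+)$ and $(\eta,f_-)$ lead to the same state $z'$. By Step~2, $Q_1(z',A_+)=Q_1(z',A_-)=1$, which is a contradiction.
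\end{proof}

\subsection{The growth rate in a box with random boundary}\label{SectStatic}

\subsubsection*{Symbols of observables}
The real zeros of $P$ are $\pm\kappa$, where $e^{\I\kappa\cdot e_3}=-e^{\I\theta_3}$ and $e^{\I\kappa\cdot e_2}=-e^{\I\theta_2}$. Since $\theta_2+\theta_3<\pi$, we have $4\kappa\neq0$ in the dual torus. The differential of $P$ at $\kappa$ is a bijection from $\R^2$ to $\C$. Cutting off $1/P$ smoothly around $\pm\kappa$ in (\ref{eqK}) gives, for large $|x|$,
\begin{equation}\label{eqAsympt}
J_0(x)=2\,\mathrm{Re}\big(e^{\I\kappa\cdot x}\omega(x)\big)+O(|x|^{-\infty}),\qquad|\partial^\alpha\omega(x)|\leq C_\alpha|x|^{-1-|\alpha|},
\end{equation}
with $\omega$ smooth. By the leading order asymptotics in~\cite{KOS03}, $|\omega(x)|\geq c/|x|$.

An \emph{observable} $R$ is a finite real linear combination of variables $n_i(x)$ and $V_i(x)$, minus its mean. By (\ref{eqK}) and (\ref{eqCFinfinite}), the mean of each of these variables is a multiple of one entry of $\K^{-1}$. So the subtracted mean takes the form $\sum_{y,y'}c(y,y')\K^{-1}(b_y,w_{y'})$. We define the \emph{symbol}
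\begin{equation}
\widehat R(k,k')=\sum_{y,y'}c(y,y')\,e^{\I(k\cdot y-k'\cdot y')}.
\end{equation}
Translating $R$ by $x$ multiplies its symbol by $e^{\I(k-k')\cdot x}$. We call $R$ \emph{flat} if the restriction of $\widehat R$ to the complex surface $\{P(k)=P(k')=0\}$ vanishes at $(\kappa,\kappa)$ together with its first derivatives. Set
\begin{equation}
D_1=n_1(e_3)-n_1(0),\qquad D_2=n_1(e_2)-n_1(0),\qquad D_3=n_2(e_3)-n_2(0).
\end{equation}
By (\ref{eqHeight}) these are second differences of $h$. The corresponding differential operators are linearly independent.

\begin{lem}\label{LemFlat}
Assume (\ref{eqRates}). There are real numbers $d_l$, and real numbers $d_l'$ not all zero, such that
\begin{equation}
R^1=V(0)-v-\sum_iu_i(n_i(0)-\rho_i)-\sum_ld_lD_l\qquad\textrm{and}\qquad R^0=\sum_ld_l'D_l
\end{equation}
are flat.
\end{lem}
\begin{proof}
Let $X_1,X_2,X_3$ be the three terms of $P(k)$. On the diagonal $k=k'$, the symbol of $n_i$ is $X_i$. The vertices $w$ and $b$ of Theorem~\ref{ThmCF} are joined by a path with edges of types $j,i,k$, so the symbol of $V_i$ is $-X_jX_k/X_i$. We parameterize the curve $\{P=0\}$ by $\zeta=-X_2/X_1$. Then $\kappa$ corresponds to a non-real point $\Omega$ with $|\Omega|=a_2/a_1$ and $|1-\Omega|=a_3/a_1$. On the curve, the diagonal symbol of $V(0)-\sum_iu_in_i(0)$ is $a_1q(\zeta)$, where
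\begin{equation}
q(\zeta)=\gamma_1\zeta(\zeta-1)+\gamma_2\frac{\zeta-1}{\zeta}+\gamma_3\frac{\zeta}{\zeta-1}-u_1+u_2\zeta-u_3(\zeta-1).
\end{equation}

At $\kappa$ we have $\overline{X_i}=a_i^2/X_i$. The conjugate of $X_1+X_2+X_3=0$ therefore reads $-X_jX_k/X_i=(a_k^2X_j+a_j^2X_k)/a_i^2$. By (\ref{eqSpeed}) this gives $q(\Omega)=0$. Now
\begin{equation}
\zeta(\zeta-1)q(\zeta)-\gamma_1(\zeta-\Omega)^2(\zeta-\overline\Omega)^2
\end{equation}
is a real polynomial of degree at most three. It vanishes at $\Omega$ and $\overline\Omega$, and by (\ref{eqRates}) also at $0$ and $1$. So it is zero, and $q$ has a double zero at $\Omega$.

It follows that, off the diagonal, the symbol of $V(0)-\sum_iu_in_i(0)$ is a complex multiple of $\zeta-\zeta'$ up to second order terms. The same holds for each $D_l$. For $D_1$ and $D_2$ the multiples are $a_1/\Omega$ and $a_1/(1-\Omega)$, which span $\C$ over $\R$. Both claims follow.
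\end{proof}

\subsubsection*{The inverse Kasteleyn matrix of the box}
Let $B$ be the set of triangles in the rhombus $\{t_1e_1+t_2e_2:|t_1|,|t_2|\leq\ell\}$. Let $\CF_\ell$ be generated by the dimers which do not have both endpoints in $B$. Given $\CF_\ell$, the tiling is a uniform dimer covering of the graph $\Gamma$ obtained from $B$ by deleting the vertices matched to the outside. No cycle of $\Gamma$ surrounds a deleted vertex, so Kenyon's local statistics formula~\cite{Ken97} holds with $\K_\Gamma$. Set
\begin{equation}
J(x,y)=\K_\Gamma^{-1}(b_x,w_y),\qquad\delta(x,y)=J(x,y)-J_0(x-y).
\end{equation}
Away from the boundary of $B$, the function $\delta$ is annihilated by $\K$ in each of its two variables. These two relations have the symbols $P(k)$ and $P(k')$.

\begin{lem}\label{LemCrude}
For $x,y$ in the interior of the rhombus with $|x-y|$ large enough, $\E|J(x,y)|\leq C|x-y|$. Moreover, for every observable $R$,
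\begin{equation}\label{eqCondExp}
\E\Big|\E[R\,|\,\CF_\ell]-\sum_{y,y'}c(y,y')\delta(y,y')\Big|\leq Ce^{-c\ell}.
\end{equation}
\end{lem}
\begin{proof}
For interior vertices $b,w$, summing over the dimers outside $B$ gives
\begin{equation}\label{eqMonomer}
\E\bigg[\frac{Z_{\Gamma\setminus\{b,w\}}}{Z_\Gamma}\bigg]=\lim_n\E_{G_n}\bigg[\frac{Z_{\Gamma\setminus\{b,w\}}}{Z_\Gamma}\bigg]\leq\limsup_n\frac{Z_{G_n\setminus\{b,w\}}}{Z_{G_n}}.
\end{equation}
We bound the right side by the switching argument of~\cite{KRS96}. Let $b'$ be a neighbour of $w$ and $w'$ a neighbour of $b$. Superpose a covering of $G_n\setminus\{b,w\}$, a covering of $G_n\setminus\{b',w'\}$ and the edges $bw'$, $b'w$. The result is a union of even cycles, hence a superposition of two coverings of $G_n$. On the cycles through the two extra edges the original coverings can be recovered. On the other cycles the number of decompositions is unchanged. Thus
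\begin{equation}
Z_{G_n\setminus\{b,w\}}\,Z_{G_n\setminus\{b',w'\}}\leq CZ_{G_n}^2.
\end{equation}
By Cramer's rule, $|\K_G^{-1}(b,w)|\leq Z_{G\setminus\{b,w\}}/Z_G$ for $G=\Gamma$ and $G=G_n$, and for any pair of vertices. So $\E|\K_\Gamma^{-1}(b,w)|\leq C/|\K^{-1}(b',w')|$. For $(b,w)=(b_x,w_y)$ take $w'=w_x$, and $b'=b_y$ or $b'=b_{y+e_3}$. Since $e^{\I\kappa\cdot e_3}\notin\R$, (\ref{eqAsympt}) shows that one of the two choices has $|\K^{-1}(b',w')|\geq c/|x-y|$. This proves the first claim.

For the variables $n_i$ the difference in (\ref{eqCondExp}) is zero. For $V_i$, let $Y$ be the left side of (\ref{eqCFfinite}) and take $m=\lfloor c\ell\rfloor$. Then $Y\geq\E[V_i^{<m}\,|\,\CF_\ell]$. By (\ref{eqMonomer}) and Theorem~\ref{ThmCF}, $\E[Y]\leq\E[V_i]$. Hence $\E|Y-\E[V_i\,|\,\CF_\ell]|\leq2\E[V_i-V_i^{<m}]\leq Ce^{-c\ell}$.
\end{proof}

The next lemma improves this crude bound. Fix $M=1000$ and $r=\ell^{9/10}$.

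\begin{lem}\label{LemPoly}
With probability $1-O(\ell^{-20})$ there are polynomials $p_{\sigma\sigma'}$ on $\R^2\times\R^2$, of degree at most $M$ in each argument and with coefficients $O(r^{-9/20})$, such that for $|x|,|y|\leq r$,
\begin{equation}\label{eqPoly}
\delta(x,y)=\sum_{\sigma,\sigma'=\pm}e^{\I\kappa\cdot(\sigma x-\sigma'y)}p_{\sigma\sigma'}(x/r,y/r)+O(\ell^{-70}).
\end{equation}
\end{lem}
\begin{proof}
Multiply $\delta(x,y)$ by the indicator of $\{|x|\leq c\ell,\ |y|\leq2c\ell\}$, apply $\K$ in both variables, and invert with $J_0$. For $|x|,|y|\leq r$ we obtain
\begin{equation}
\delta(x,y)=\sum_{x',y'}J_0(x-x')\,\Xi(x',y')\,J_0(y'-y).
\end{equation}
Here $x'$ and $y'$ lie within bounded distance of the circles of radii $c\ell$ and $2c\ell$, and $\Xi(x',y')$ is a bounded linear combination of nearby values of $\delta$. By Lemma~\ref{LemCrude}, $\E\sum|\Xi|\leq C\ell^3$. So $\sum|\Xi|\leq\ell^{23}$ with probability $1-O(\ell^{-20})$. Insert (\ref{eqAsympt}) and expand $\omega$ to order $M$ in $x$ and in $y$. As $(r/\ell)^M=\ell^{-100}$, we get (\ref{eqPoly}) with $p_{-\sigma,-\sigma'}=\overline{p_{\sigma\sigma'}}$. It remains to bound the largest modulus $S$ of a coefficient.

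Let $\psi,\psi'$ be smooth functions with disjoint compact supports in the unit disc, and set
\begin{equation}
X=\frac1{r^2}\sum_x\psi\Big(\frac xr\Big)e^{-2\I\kappa\cdot x}(n_1(x)-\rho_1),\qquad Y=\frac1{r^2}\sum_y\psi'\Big(\frac yr\Big)e^{\pm2\I\kappa\cdot y}(n_1(y)-\rho_1).
\end{equation}
Summing over the lines parallel to $e_1$ shows that $X$ and $Y$ are $O(r^{-1/2})$ in every $L^p$. So their bilinear conditional covariance satisfies $|\Cov(X,Y\,|\,\CF_\ell)|\leq r^{-9/10}$ with probability $1-O(\ell^{-\infty})$. On the other hand, on the supports,
\begin{equation}
\Cov(n_1(x),n_1(y)\,|\,\CF_\ell)=-a_1^2J(x,y)J(y,x)=-a_1^2\delta(x,y)\delta(y,x)+O(Sr^{-1}+r^{-2}).
\end{equation}
Insert (\ref{eqPoly}). Since $4\kappa\neq0$, exactly one of the sixteen products contributes a non-oscillating sum to $\Cov(X,Y\,|\,\CF_\ell)$. It is $\Pi(x,y)=p_{++}(x,y)\overline{p_{++}(y,x)}$ for the upper sign in $Y$, and $\Pi(x,y)=p_{+-}(x,y)p_{+-}(y,x)$ for the lower sign. By Poisson summation,
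\begin{equation}\label{eqMoments}
\Big|\iint\psi(x)\psi'(y)\Pi(x,y)\,\D x\,\D y\Big|\leq C\big(r^{-9/10}+Sr^{-1}+S^2r^{-1}\big).
\end{equation}

Let $\psi$ and $\psi'$ run over the monomials of degree at most $2M$, multiplied by two fixed non-negative bump functions. The maximum of the left side of (\ref{eqMoments}) is then a norm of $\Pi$. For polynomials of bounded degree, compactness gives $\|pp'\|\geq c\|p\|\|p'\|$. So the maximum is at least $cS^2$ for one of the two signs, and $S\leq Cr^{-9/20}$.
\end{proof}

To remove the oscillating terms in (\ref{eqPoly}), fix a finitely supported $\varpi:\Lambda\to\R$ whose Fourier transform is $1+O(|k|^3)$ at the origin and vanishes at $\pm2\kappa$ together with its derivatives up to order $2M$. Set $\widetilde R=\sum_x\varpi(x)\tau_xR$.

\begin{prop}\label{PropDecay}
If $R$ is flat, then $\|\E[\widetilde R\,|\,\CF_\ell]\|_2\leq C\ell^{-11/5}$.
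\end{prop}
\begin{proof}
Flatness means that $\widehat R=\alpha P(k)+\alpha'P(k')$ up to second order at $(\kappa,\kappa)$, for some $\alpha,\alpha'\in\C$. Choose trigonometric polynomials $A,A'$ with real coefficients such that $A(\kappa)=\alpha$ and $A'(\kappa)=\alpha'$. Subtracting $A(k)P(k)+A'(k')P(k')$ from the symbol does not change the sums $\sum c(y,y')\delta(x+y,x+y')$. So we may assume that $\widehat R$ and its full gradient vanish at $\pm(\kappa,\kappa)$.

Now apply (\ref{eqCondExp}) to $\widetilde R$ and insert (\ref{eqPoly}). The terms with $\sigma\neq\sigma'$ are annihilated by $\varpi$. In the terms with $\sigma=\sigma'$ only derivatives of $p_{\sigma\sigma}$ of order at least two survive. Therefore, with probability $1-O(\ell^{-20})$,
\begin{equation}
|\E[\widetilde R\,|\,\CF_\ell]|\leq Cr^{-2-9/20}\leq C\ell^{-11/5}.
\end{equation}
The remaining event contributes at most $C\|\widetilde R\|_4\,\ell^{-5}$ to the $L^2$ norm.
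\end{proof}

\subsubsection*{From observables to flows}
The following is Wilson's spectral gap bound~\cite{Wil04}. We recall the argument, since the boundary condition is arbitrary.

\begin{lem}\label{LemGap}
If $F\in L^2$ and $\E[F\,|\,\CF_\ell]=0$, then $F=\dv\Phi$ for a flow $\Phi$ supported on labels in the rhombus, with $\CE(\Phi)\leq C\ell^2\|F\|_2^2$.
\end{lem}
\begin{proof}
Given $\CF_\ell$, the possible surfaces are those between a minimal and a maximal one. Describe a surface by the endpoints $z(c_2,c_3)$ of its half-lines in direction $e_1$, and call $c_2-c_3$ the column of the endpoint. The movable endpoints lie in $W-1=O(\ell)$ consecutive columns, which we number $1,\ldots,W-1$. Let each endpoint be resampled at rate one, uniformly in its allowed interval.

Raising one endpoint by one changes at most one allowed interval in each of the two adjacent columns, by raising one of its ends by one. The mean of that interval increases by $1/2$. Give a cube in column $n$ the weight $\sin(\pi n/W)$. Under the monotone coupling, the weighted volume between two surfaces which differ by one cube then contracts at rate at least $1-\cos(\pi/W)$. By path coupling, the spectral gap is at least $c\ell^{-2}$.

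The Dirichlet form of this chain is at most $C\,\E[\sum_f\gamma_f(\nabla_fU)^2\,|\,\CF_\ell]$, where $f$ runs over the removals which preserve the boundary condition. So the reversible chain which adds and removes these towers at rates $\gamma_f$ also has gap at least $c\ell^{-2}$. Let $L_B$ be its generator and solve $-L_BU=F$. Take $\Phi=\nabla_fU$ on these removals and $\Phi=0$ elsewhere.
\end{proof}

From now on $o(1)$ denotes a process which tends to zero in probability, uniformly in $t\leq T$.

\begin{cor}\label{CorFlow}
If $R$ is flat, then there is $\Phi\in\CH$ such that, for every $\varphi$,
\begin{equation}
\int_0^{N^2t}\sum_x\varphi_s(x)\,\tau_xR(\eta_s)\,\D s=I^N_t(\Phi)+o(1).
\end{equation}
\end{cor}
\begin{proof}
Replacing $R$ by $\widetilde R$ changes the integrand by $O(N^{-3})$ in $L^2$. Set $R_0=\widetilde R$ and $R_n=\E[\widetilde R\,|\,\CF_{2^n}]$ for $n\geq1$. By Proposition~\ref{PropDecay} and Lemma~\ref{LemGap}, $R_n\to0$ in $L^2$ and $R_{n-1}-R_n=\dv\phi_n$. Here $\phi_n$ is supported on $O(4^n)$ labels and $4^n\CE(\phi_n)\leq C2^{-2n/5}$. Define
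\begin{equation}
\Phi_n=\sum_x\tau_x\phi_n,\qquad\Psi_{n,s}=\sum_x\varphi_s(x)\,\tau_x\phi_n.
\end{equation}
The Cauchy--Schwarz inequality gives
\begin{equation}
\|\Phi_n\|^2\leq C2^{-2n/5},\qquad\CE(\Psi_{n,s})\leq C2^{-2n/5}N^{-2},\qquad\CE(\Psi_{n,s}-\varphi_s\Phi_n)\leq C_nN^{-4}.
\end{equation}
Since $\sum_x\varphi_s(x)\tau_x\widetilde R=\sum_n\dv\Psi_{n,s}$, the claim follows from (\ref{eqIto}) with $\Phi=\sum_n\Phi_n$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{ThmMain}}\label{SectEnd}

\subsubsection*{Tightness}
By Poisson summation, $\sum_x\varphi_s(x)=O(N^{-\infty})$, so the additive constant in $h$ plays no role. Up to a lattice translation, $\varphi_s$ is $\varphi_0$ shifted by a bounded vector. Since $h$ is Lipschitz, a Taylor expansion and Theorem~\ref{ThmGFF} show that this shift changes the field by $O(N^{-1})$ in $L^2$. Hence $H^N_t(\varphi)$ is bounded in $L^2$ uniformly in $t\leq T$, and for fixed $t$ it converges to the free field of Theorem~\ref{ThmGFF}.

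The drift of $\sum_x\varphi_s(x)\bar h_s(x)$ is
\begin{equation}\label{eqDrift}
\sum_x\varphi_s(x)(V(x)-v)-\sum_xu\cdot\nabla\varphi_s(x)\,\bar h_s(x).
\end{equation}
Express $V(x)-v$ through $\tau_xR^1$, use (\ref{eqHeight}), sum by parts, and expand the differences of $\varphi_s$. The first order terms cancel the second sum in (\ref{eqDrift}). The third order terms are $O(N^{-3})$ in $L^2$ by the previous paragraph. So are the remainders, because $h$ is Lipschitz. We treat $R^0$ in the same way.

Let $\Phi^1,\Phi^0$ be the flows which Corollary~\ref{CorFlow} associates with $R^1,R^0$. We obtain
\begin{align}
H^N_t(\varphi)-H^N_0(\varphi)&=\int_0^tH^N_s(\CA_1\varphi)\,\D s+I^N_t(\Phi^1)+M^N_t(|f|)+o(1),\label{eqA}\\
0&=\int_0^tH^N_s(\CA_0\varphi)\,\D s+I^N_t(\Phi^0)+o(1).\label{eqB}
\end{align}
Here $\CA_0,\CA_1$ are homogeneous second order differential operators with constant real coefficients, and $\CA_0\neq0$. In (\ref{eqA}) we also replaced the jump of the field, which is the sum of $\varphi_s$ over the tower $f$, by $\varphi_s(f)|f|$. The difference is a flow of energy $O(N^{-4})$.

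The time integrals in (\ref{eqA}) and (\ref{eqB}) are $C$-tight by Kolmogorov's criterion. So $H^N(\varphi)$ is $C$-tight by Lemma~\ref{LemMart}.

\subsubsection*{The fluctuation--dissipation relation}
Let $\beta\in\CH$ be local. Then $\chi_s:=\dv(\varphi_s\beta)=\sum_x\varphi_s(x)\tau_x\chi$ for a centered quasi-local function $\chi$. Define $\Theta\beta\in\CH$ by $\Theta\beta(\eta,f)=\sum_x\nabla_f\tau_x\chi(\eta)$. By translation invariance,
\begin{equation}\label{eqMeanZero}
\langle\Theta\beta,1\rangle=-\E[L^*\chi]=0.
\end{equation}
By Lemma~\ref{LemIntertwine}, $(\partial_s+L)\chi_s$ is the divergence of $(\partial_s\varphi_s)\beta+\CQ(\varphi_s\beta)$. This flow differs from $\varphi_s\CQ\beta$ by a flow of energy $O(N^{-4})$. Likewise, $\nabla_f\chi_s$ differs from $\varphi_s\Theta\beta$ by a flow of energy $O(N^{-4})$. Dynkin's formula and (\ref{eqIto}) give
\begin{equation}
\chi_{N^2t}(\eta_{N^2t})-\chi_0(\eta_0)=I^N_t(\CQ\beta)+M^N_t(\Theta\beta)+o(1).
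\end{equation}
The right side is $C$-tight. For fixed $t$, the left side tends to zero by the ergodic theorem. Hence
\begin{equation}\label{eqFD}
I^N_t(\CQ\beta)=-M^N_t(\Theta\beta)+o(1).
\end{equation}
By Lemma~\ref{LemMart} and (\ref{eqIto}), this implies $\|\Theta\beta\|\leq C\|\CQ\beta\|$.

By Proposition~\ref{PropLiouville} there are $(\alpha_1,\alpha_0)\neq(0,0)$ and local flows $\beta_n$ such that $-\CQ\beta_n\to\alpha_1\Phi^1+\alpha_0\Phi^0$ in $\CH$. The flows $\Theta\beta_n$ then form a Cauchy sequence. Set
\begin{equation}
\Psi=\alpha_1|f|+\lim_n\Theta\beta_n,\qquad\CA=\alpha_1\CA_1+\alpha_0\CA_0.
\end{equation}
The bounds on $I^N$ and $M^N$ are uniform in $N$, so (\ref{eqA}), (\ref{eqB}) and (\ref{eqFD}) give
\begin{equation}\label{eqFinal}
\alpha_1\big(H^N_t(\varphi)-H^N_0(\varphi)\big)=\int_0^tH^N_s(\CA\varphi)\,\D s+M^N_t(\Psi)+o(1).
\end{equation}

\subsubsection*{Identification of the limit}
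Let $(H,W)$ be a limit point of $(H^N,M^N(\Psi))$. The $M^N(\Psi)$ are bounded in $L^2$, so the $W(\varphi)$ are martingales in the filtration of $(H,W)$. By Lemma~\ref{LemMart} they are Brownian motions with covariance $t\|\Psi\|^2\int\varphi\varphi'$.

Suppose that $\alpha_1=0$. Then $\int_0^tH_s(\CA_0\varphi)\D s$ is a continuous martingale of finite variation, hence zero. By continuity, $H_0(\CA_0\varphi)=0$ for all $\varphi$. This is impossible, since $H_0$ is a free field and $\CA_0\neq0$. So we may take $\alpha_1=1$, and
\begin{equation}\label{eqLimit}
H_t(\varphi)=H_0(\varphi)+\int_0^tH_s(\CA\varphi)\,\D s+W_t(\varphi).
\end{equation}

Each $H_t$ is the free field of Theorem~\ref{ThmGFF}. It\^o's formula for $H_t(\varphi)^2$ therefore gives
\begin{equation}
\frac2\pi\int\varphi\,(-\Delta)^{-1}\CA\varphi+\|\Psi\|^2\int\varphi^2=0
\end{equation}
for all test functions. Thus $\CA=\nu\Delta$ with $\nu=\pi\|\Psi\|^2/2<\infty$. By (\ref{eqMeanZero}), $\langle\Psi,1\rangle=\langle|f|,1\rangle=v$. Since $\|1\|^2=\lambda$, the Cauchy--Schwarz inequality gives $\nu\geq\pi v^2/(2\lambda)$.

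Finally, (\ref{eqLimit}) extends by $L^2$ continuity to Schwartz functions of integral zero. Testing it against $e^{\nu(t-s)\Delta}\varphi$ gives
\begin{equation}
H_t(\varphi)=H_0(e^{\nu t\Delta}\varphi)+\int_0^t\D W_s(e^{\nu(t-s)\Delta}\varphi),
\end{equation}
with $W$ independent of $H_0$. So every limit point is the stationary solution of (\ref{eqSHE}). This proves Theorem~\ref{ThmMain}.

\appendix

\section{Construction of the dynamics}\label{AppExist}
Here we prove Proposition~\ref{PropExist}. Fix $T$ and let $U$ be the ball of radius $\ell^4$. Let $Y$ be the Markov chain on the restrictions of tilings to $U$ which jumps from $\sigma$ to $\sigma'\neq\sigma$ at rate
\begin{equation}
\E\Big[\sum_{g\in\Add(\eta)}\gamma_g\Id_{\eta^g|_U=\sigma'}\,\Big|\,\eta|_U=\sigma\Big].
\end{equation}
By Theorem~\ref{ThmTon}, the marginal of $\mu$ is stationary for $Y$. A tower in the interior of $U$ is added at rate $\gamma_g$. By (\ref{eqSwap}), the reversed chain removes it at the same rate. We start $Y$ from $\eta_0|_U$ and use the Poisson clocks for these interior moves.

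The total jump rate of $Y$ is $O(\ell^8)$ in $L^2$. So, by stationarity, the probability that $Y$ has a gap of length $\ell$ at some time before $T$ is at most $C\ell^Ce^{-c\ell}$. Suppose that there is no such gap, and let $\ell'\in\{\ell,\ell+1\}$. At distance more than $C\ell$ from the boundary of $U$, a new disagreement between $Y$ and $\eta^{(\ell')}$ requires both a ring and an old disagreement within distance $C\ell$. To reach the ball of radius $\ell^4/2$, a disagreement thus needs a chain of $n\geq c\ell^3$ successive rings. This has probability at most $C\ell^C(C\ell^2T)^n/n!$.

Both bounds are summable in $\ell$. By the Borel--Cantelli lemma, for all large $\ell$ the processes $\eta^{(\ell)}$, $\eta^{(\ell+1)}$ and $Y$ agree in the ball of radius $\ell^4/2$ up to time $T$. So the limit exists and is stationary. The forward and backward intensities pass to the limit from those of $Y$, because the numbers of jumps near a fixed site are bounded in $L^2$. The same bound on chains of rings shows that the mark of Section~\ref{SectTower} stays in the ball of radius $\ell^4/4$. So the marked process has a limit too.

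\section{The Hessian of the speed}\label{AppHess}
Let $v_1=a_2a_3/a_1=(\cot\theta_2+\cot\theta_3)^{-1}$. In a direction $(t_1,t_2,t_3)$ of the variables $\theta_i$, with $\sum_it_i=0$, its first derivative is $(a_3^2t_2+a_2^2t_3)/a_1^2$. This gives $\D v=\sum_iu_i\,\D\rho_i$. Using $2t_2t_3=t_1^2-t_2^2-t_3^2$, its second derivative is
\begin{equation}
\frac{2a_1a_2a_3}{a_1^3}\Big(\frac{t_1^2}{a_1}-\cos\theta_3\,\frac{t_2^2}{a_2}-\cos\theta_2\,\frac{t_3^2}{a_3}\Big).
\end{equation}
Let $\Sigma$ be the Gram matrix of the unit vectors $e_i/|e_i|$, so that $\Sigma_{ii}=1$ and $\Sigma_{ij}=-\cos\theta_k$. The Hessian of $v$ is a positive multiple of
\begin{equation}\label{eqHessForm}
\sum_{i,l}\frac{\gamma_i}{a_i^3}\,\Sigma_{il}\,\frac{t_l^2}{a_l}.
\end{equation}
The forms $t_1^2,t_2^2,t_3^2$ are linearly independent, and the kernel of $\Sigma$ is spanned by $(a_1,a_2,a_3)$. So (\ref{eqHessForm}) vanishes if and only if (\ref{eqRates}) holds. Write $t_l=e_l\cdot y$ with $y\in\R^2$. The trace of $t_l^2/a_l$ is proportional to $a_l$, so (\ref{eqHessForm}) has trace zero. Its determinant is therefore negative unless it vanishes. This proves Proposition~\ref{PropHess}.

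\begin{thebibliography}{99}

\bibitem{BCF18} A.~Borodin, I.~Corwin and P.L.~Ferrari, \emph{Anisotropic $(2+1)$d growth and Gaussian limits of $q$-Whittaker processes}, Probab. Theory Relat. Fields \textbf{172} (2018).

\bibitem{BCT17} A.~Borodin, I.~Corwin and F.L.~Toninelli, \emph{Stochastic heat equation limit of a $(2+1)$d growth model}, Comm. Math. Phys. \textbf{350} (2017).

\bibitem{BF08} A.~Borodin and P.L.~Ferrari, \emph{Anisotropic growth of random surfaces in $2+1$ dimensions}, Comm. Math. Phys. \textbf{325} (2014).

\bibitem{Bou07} C.~Boutillier, \emph{Pattern densities in non-frozen planar dimer models}, Comm. Math. Phys. \textbf{271} (2007), arXiv:math/0603324.

\bibitem{CET23} G.~Cannizzaro, D.~Erhard and F.~Toninelli, \emph{The stationary AKPZ equation: logarithmic superdiffusivity}, Comm. Pure Appl. Math. \textbf{76} (2023).

\bibitem{CGT26} G.~Cannizzaro, H.~Giles and F.~Toninelli, \emph{The dynamical bead model}, arXiv:2610.25348.

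\bibitem{CMT25} G.~Cannizzaro, Q.~Moulard and F.~Toninelli, \emph{Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension}, arXiv:2501.00344.

\bibitem{CLO01} C.-C.~Chang, C.~Landim and S.~Olla, \emph{Equilibrium fluctuations of asymmetric simple exclusion processes in dimension $d\geq3$}, Probab. Theory Relat. Fields \textbf{119} (2001).

\bibitem{CF15} S.~Chhita and P.L.~Ferrari, \emph{A combinatorial identity for the speed of growth in an anisotropic KPZ model}, Ann. Inst. Henri Poincar\'e D \textbf{4} (2017), arXiv:1508.01665.

\bibitem{CFT19} S.~Chhita, P.L.~Ferrari and F.L.~Toninelli, \emph{Speed and fluctuations for some driven dimer models}, Ann. Inst. Henri Poincar\'e D \textbf{6} (2019).

\bibitem{GOS01} G.~Giacomin, S.~Olla and H.~Spohn, \emph{Equilibrium fluctuations for $\nabla\varphi$ interface model}, Ann. Probab. \textbf{29} (2001).

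\bibitem{KRS96} C.~Kenyon, D.~Randall and A.~Sinclair, \emph{Approximating the number of monomer-dimer coverings of a lattice}, J. Stat. Phys. \textbf{83} (1996).

\bibitem{Ken97} R.~Kenyon, \emph{Local statistics of lattice dimers}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{33} (1997).

\bibitem{KenLectures} R.~Kenyon, \emph{Lectures on dimers}, IAS/Park City Math. Ser. \textbf{16} (2009).

\bibitem{KOS03} R.~Kenyon, A.~Okounkov and S.~Sheffield, \emph{Dimers and amoebae}, Ann. of Math. \textbf{163} (2006).

\bibitem{Koz85} S.M.~Kozlov, \emph{The method of averaging and walks in inhomogeneous environments}, Russian Math. Surveys \textbf{40} (1985).

\bibitem{LY97} C.~Landim and H.-T.~Yau, \emph{Fluctuation-dissipation equation of asymmetric simple exclusion processes}, Probab. Theory Relat. Fields \textbf{108} (1997).

\bibitem{LT22} V.~Lerouvillois and F.~Toninelli, \emph{Hydrodynamic limit for a 2D interlaced particle process}, Ann. Appl. Probab. \textbf{32} (2022).

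\bibitem{LZ88} T.J.~Lyons and W.~Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque \textbf{157--158} (1988).

\bibitem{Mou26} Q.~Moulard, \emph{Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process}, arXiv:2610.18847.

\bibitem{Pet12} L.~Petrov, \emph{Asymptotics of random lozenge tilings via Gelfand-Tsetlin schemes}, Probab. Theory Relat. Fields \textbf{160} (2014).

\bibitem{Shef05} S.~Sheffield, \emph{Random surfaces}, Ast\'erisque \textbf{304} (2005).

\bibitem{dT07} B.~de~Tili\`ere, \emph{Scaling limit of isoradial dimer models and the case of triangular quadri-tilings}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{43} (2007).

\bibitem{Ton15} F.L.~Toninelli, \emph{A $(2+1)$-dimensional growth process with explicit stationary measures}, Ann. Probab. \textbf{45} (2017), arXiv:1503.05339.

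\bibitem{Wol91} D.E.~Wolf, \emph{Kinetic roughening of vicinal surfaces}, Phys. Rev. Lett. \textbf{67} (1991).

\end{thebibliography}

\end{document}
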